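\documentclass[10pt, a4paper]{article}
\usepackage{titlesec}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{a4wide}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\z}{\zeta}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Dh}{\Delta_h}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\titleformat{\section}{\normalfont\scshape\centering}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{0.5em}{}

\begin{document}
\title{\textbf{Cyclic vectors in the Bergman spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
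\maketitle

\begin{abstract}
We characterize the cyclic vectors of the Bergman spaces $A^p_\alpha$, for all $0<p<\infty$ and $\alpha>-1$. A function $f$ is cyclic exactly when it has no zeros, its Korenblum singular measure vanishes, and every dyadic partition of unity with finite entropy relative to $|f|^p dA_\alpha$ satisfies the Beurling--Carleson condition. The last condition is the one missing from Korenblum's conjecture, which was disproved by Borichev and Hedenmalm. As an application we determine which lower bounds on $|f|$ force cyclicity.
\end{abstract}

\section{Introduction}

For $0<p<\infty$ and $\alpha>-1$, the Bergman space $A^p_\alpha$ consists of the analytic functions $f$ in the unit disk $\D$ for which $|f|^p$ is integrable against $dA_\alpha(\z)=(1-|\z|^2)^\alpha dA(\z)$. We write $A^p$ when $\alpha=0$. The closure of the polynomial multiples of $f$ is denoted by $[f]$, and $f$ is \textit{cyclic} if $[f]=A^p_\alpha$. To describe the cyclic vectors is one of the basic problems of the subject (see \cite{DS,HKZ}), and the aim of this paper is to solve it.

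We were led to the problem by the work of Aleman and Malman \cite{AM} on Hilbert spaces with a contractive backward shift. For shift invariant spaces of finite rank they describe all backward shift invariant subspaces. The classical example of infinite rank is the Dirichlet space, whose backward shift invariant subspaces correspond to the orthogonal complements of shift invariant subspaces of $A^2$. It is shown in \cite{AM} that derivatives of disk algebra functions are dense in $[f]^\perp$, although a nontrivial $[f]^\perp$ may contain no nonzero function from any $A^{2+\delta}$. This leaves the question of when $[f]^\perp$ is nontrivial in the first place.

Two obstructions to cyclicity have long been known. One is a zero in $\D$, and the other was found by Korenblum \cite{K1,K2}. A closed subset $E$ of the circle $\T$ is a \textit{Beurling--Carleson set} if it has measure zero and its complementary arcs satisfy $\sum|I|\log(1/|I|)<\infty$. For a zero-free $f\in A^p_\alpha$, the \textit{singular measure} of $f$ is defined on such sets by
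\begin{equation}\label{sing}
\sigma_f(E)=\lim_{\delta\to0}\,\lim_{r\to1}\int_{E_\delta}\log|f(r\xi)|\,dm(\xi),
\end{equation}
where $E_\delta$ is the $\delta$-neighbourhood of $E$ in $\T$. Cyclicity implies $\sigma_f=0$. The converse holds for singular inner functions, by work of Korenblum and of Roberts \cite{R}, and for zero-free functions lying in a strictly smaller Bergman space, by Brown and Korenblum \cite{BK}. Korenblum conjectured that it holds in general. Borichev and Hedenmalm \cite{BH} disproved this with a noncyclic $f\in A^p$ such that $1/f\in A^p$.

Descriptions of a different nature are available in particular spaces. Aleman, Richter and Sundberg \cite{ARS} proved that the cyclic vectors of $A^p$ are the $A^p$-outer functions of \cite{K3}, which are defined by an extremal property involving all polynomial multiples of $f$. Ivrii \cite{I} related the subspaces $[f]$ of $A^2_1$ to solutions of the Gauss curvature equation. To our knowledge, no condition on the size of $|f|$ that completes Korenblum's criterion has been found in any Bergman space. We give one for all of them.

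Identify $\T$ with $I_0=[0,1)$. For a dyadic interval $I\subset I_0$ of length $|I|=2^{-\ell(I)}$ put
\[
T_I=\{re^{2\pi ix}: x\in I,\ \pi|I|<\log(1/r)\le2\pi|I|\},\qquad b_I=\frac1{|I|}\int_{T_I}|f|^p\,dA_\alpha .
\]

\begin{definition}
A \textit{partition} is a family $\theta=(\theta_I)$ of nonnegative numbers, indexed by the dyadic intervals, such that $\sum_I\theta_I\one_I=1$ almost everywhere. Its \textit{Beurling--Carleson sum} and its \textit{entropy relative to $f$} are
\[
\Lambda(\theta)=\sum_I\theta_I|I|\,\ell(I),\qquad \E_f(\theta)=\sum_I\theta_I|I|\log^+\frac{\theta_I}{b_I}.
\]
\end{definition}

\begin{thm}\label{main}
Let $0<p<\infty$ and $\alpha>-1$. A function $f\in A^p_\alpha$ is cyclic if and only if
\begin{enumerate}[(i)]
\item $f$ has no zeros in $\D$,
\item $\sigma_f(E)=0$ for every Beurling--Carleson set $E$,
\item every partition $\theta$ with $\E_f(\theta)<\infty$ satisfies $\Lambda(\theta)<\infty$.
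\end{enumerate}
\end{thm}

Condition (iii) is easiest to read when $\theta$ takes only the values $0$ and $1$. Then $\theta$ is a division of almost all of $\T$ into arcs, and $\E_f(\theta)$ measures how far $|f|$ falls short of the critical size $(1-|\z|)^{-(\alpha+1)/p}$ above these arcs. The condition forbids $f$ to be nearly critical above a division whose Beurling--Carleson sum diverges. It persists when $|f|$ is decreased. It is automatic if $f\in A^p_{\alpha-\eta}$ for some $\eta>0$, because $\theta s\le\theta\log^+(\theta/b)+be^s$. Thus it accounts for the difference between \cite{BK} and \cite{BH}.

The criterion is precise enough to settle the quantitative form of a question going back to Shapiro \cite{S}: how small may $|f|$ be allowed to get if $f$ is to be cyclic? A bound $|f(\z)|\ge c(1-|\z|)^s$ does not suffice, by \cite{BH}. Borichev \cite{B} showed that \eqref{lower} below suffices when $\psi(t)=t^\beta$ and $\beta<1/2$.

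\begin{thm}\label{below}
Let $\psi$ be positive, increasing and concave on $[0,\infty)$. Every $f\in A^p_\alpha$ which satisfies
\begin{equation}\label{lower}
\log|f(\z)|\ge-\psi\Big(\log\frac1{1-|\z|}\Big),\qquad \z\in\D,
\end{equation}
is cyclic if and only if $\int_1^\infty\psi(t)t^{-2}\,dt<\infty$.
\end{thm}

The proof of Theorem \ref{main} compares a nonlinear equation in the disk with a recursion on the dyadic tree. The equation is of Gauss curvature type. Its use in Bergman spaces is due to Kraus \cite{Kr}, and the idea of letting constant boundary values tend to infinity is taken from \cite{I}. The main difficulty is that a Poisson integral can be far larger than the corresponding dyadic average. We deal with this in Proposition \ref{super}, after collecting the necessary estimates in Section \ref{basic}. Theorem \ref{main} is proved in Section \ref{proofsec} and Theorem \ref{below} in Section \ref{appl}. We do not use extremal functions or the Beurling-type theorem of \cite{ARS}, which fails for $\alpha>1$ \cite{LXY}. For the forward shift on the Dirichlet space, the analogous conjecture of Brown and Shields has recently been disproved as well \cite{CFG,M}.

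\section{Basic estimates}\label{basic}

\subsection{Notation.} From now on $a=\alpha+1$ and $f\in A^p_\alpha$ has no zeros. In Sections \ref{basic} and \ref{eqsec}, the constants $c,C>0$ and those implicit in $\lesssim$ and $\asymp$ depend only on $p$ and $\alpha$. Later they may depend on the data of the problem, but never on a dyadic interval or on the parameters $n$ and $N$.

We write $\z=e^{2\pi iz}$, $z=x+iy$, and regard functions in $\D$ as $1$-periodic functions in the upper half-plane. Families indexed by dyadic intervals are extended periodically, and sums run over subintervals of $I_0$ unless stated otherwise. In these coordinates $T_I=I\times(|I|/2,|I|]$. Let $Q_I=I\times(0,|I|]$, and let $z_I$ be the midpoint of the top side of $Q_I$. The Poisson kernel of the half-plane is $P_z$, and $P[\varphi]$ is the Poisson integral of $\varphi$.

The operator $\Dh=(4a)^{-1}(1-|\z|^2)^2\Delta_\z$ commutes with the automorphisms of $\D$. The Laplacian in the variable $z$ is
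\[
\Delta=\kappa\Dh,\qquad \kappa=\frac{4\pi^2a}{\sinh^2 2\pi y}\le\frac a{y^2},
\]
and $\kappa\asymp y^{-2}$ for $y\le1$. We denote by $G[g]$ the Green potential in $\D$ with $\Dh G[g]=-g$. Put
\[
w_0=a\log\frac1{1-|\z|^2},\qquad w=w_0-p\log|f|.
\]
Then $\Dh w=1$, and $b_I$ is comparable to the mean of $e^{-w}$ over $T_I$. By dominated convergence, $[f]$ is invariant under multiplication by $H^\infty$.

We shall use the following results of Korenblum \cite{K1,K2} and of Brown and Korenblum \cite{BK}; see also Chapter 7 of \cite{HKZ}.

\begin{thm}\label{kor}
Let $g$ be analytic and zero-free in $\D$, with $|g(\z)|=O((1-|\z|)^{-s})$ for some $s$. Then $\sigma_g$ is well defined by \eqref{sing}, and $\sigma_g\le0$. If $g$ is cyclic in some $A^p_\alpha$, then $\sigma_g=0$. If $\sigma_g=0$ and $g\in A^{2q}$ with $q\ge1$, then $g$ is cyclic in $A^q$.
\end{thm}

\subsection{Dyadic processes.} A \textit{process} is a real family $X=(X_I)$. Let $\overline X_I$ be the mean of its values at the two halves of $I$, and call $d_I(X)=\overline X_I-X_I$ the \textit{drift}. If $\theta_I\ge0$ and $\sum\theta_I\one_I\le1$, put
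\[
S_I=1-\sum_{J\supsetneq I}\theta_J,\qquad S'_I=S_I-\theta_I .
\]
Induction on $M$ gives the optional stopping identity
\begin{equation}\label{stop}
\sum_{\ell(I)<M}\theta_I|I|X_I+\sum_{\ell(I)=M}S_I|I|X_I=X_{I_0}+\sum_{\ell(I)<M}S'_I|I|\,d_I(X).
\end{equation}
For a partition we have $S'_I|I|=\sum_{J\subsetneq I}\theta_J|J|$. Hence $\sum_{\ell(I)=M}S_I|I|\to0$ as $M\to\infty$, and
\begin{equation}\label{time}
\Lambda(\theta)=\sum_IS'_I|I|.
\end{equation}

\subsection{A normalization.} We call $f$ \textit{normalized} if
\begin{equation}\label{norm}
\sum_{J\subset I}b_J|J|\le|I|\ \text{ for all } I,\qquad w\ge1,\qquad G[e^{-w}]\le e^{-2}.
\end{equation}

\begin{lemma}\label{normlemma}
There is an outer function $F$ with $|F|\le1$ such that $\tilde f=Ff$ is normalized. We have $[\tilde f]=[f]$ and $\sigma_{\tilde f}=\sigma_f$, and $\E_{\tilde f}(\theta)$ is finite if and only if $\E_f(\theta)$ is.
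\end{lemma}

\begin{proof}
The function $\Phi=\sum b_J\one_J$ is integrable. Its dyadic maximal function $\Phi^*$ is in weak $L^1$, so $\varphi=B\log(2+\Phi^*)$ belongs to $L^2$ for every $B>0$. Let $F$ be outer with $p\log|F|=-P[\varphi]$. Denote by $\mu_J$ the largest mean of $\Phi$ over a dyadic interval containing $J$. Since $P[\varphi]\ge c\inf_J\varphi$ on $T_J$, we may fix $B$ so that the numbers $\tilde b_J$ of $Ff$ satisfy $\tilde b_J\le b_J(2+\mu_J)^{-2}$.

For $j\ge1$ consider the intervals $J\subset I$ with $2^j\le2+\mu_J<2^{j+1}$. The maximal ones are disjoint, and the integral of $\Phi$ over each of them is at most $2^{j+1}$ times its length. Therefore
\[
\sum_{J\subset I}\tilde b_J|J|\le\sum_{j\ge1}2^{-2j}2^{j+1}|I|=2|I|.
\]
So $|Ff|^pdA_\alpha$ is a Carleson measure. By subharmonicity, $|Ff|^p(1-|\z|^2)^a$ is bounded. Its Green potential is bounded too: near the pole we use the pointwise bound, and elsewhere the Carleson condition. Multiplying $F$ by a small constant gives \eqref{norm}.

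There are $F_j\in H^\infty$ with $F_jF\to1$ pointwise and boundedly, so $[\tilde f]=[f]$. Since $\log|F|\in L^1(\T)$, the singular measure is unchanged. Finally, $0\le\log(b_J/\tilde b_J)\lesssim1+\inf_J\mathcal M\varphi$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Thus the two entropies differ by at most $C(1+\int\mathcal M\varphi)$.
\end{proof}

\subsection{Subharmonic functions and their dyadic averages.} Put $C_0=1+8/a$. Let $\F$ be the class of $F\in C^2(\D)$ with $F\ge1$ and $0\le\Dh F\le C_0$.

\begin{lemma}\label{harnack}
Let $F\in\F$.
\begin{enumerate}[(i)]
\item $(1-|\z|^2)|\nabla_\z F|\lesssim F$. In particular, $F\asymp F(z_I)$ on $T_I$.
\item For $s>0$ we have $\int_\R P_z(t)F(t+is)\,dt\le F(z+is)+C\log(1+y/s)$.
\item On a circle in the closed upper half-plane which touches $\R$, the mean of $F$ exceeds its value at the center by at most $C$.
\end{enumerate}
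\end{lemma}

\begin{proof}
It suffices to prove (i) at the origin. In $|\z|<1/2$, the function $F$ is the difference of a positive harmonic function and a potential bounded in $C^1$, so Harnack's inequality applies. Parts (ii) and (iii) follow because $F+aC_0\log y$ is superharmonic in the half-plane. For (iii), use smaller concentric circles and Fatou's lemma.
\end{proof}

Call $F\in C^2(\D)$ \textit{regular} if $F$, $\Dh F$ and $G[|\Dh F|]$ are bounded. Then $F=P[\varphi]-G[\Dh F]$ with $\varphi\in L^\infty$, and we associate with $F$ the process
\[
F_I=\frac1{|I|}\Big(\int_I\varphi\,dx-\iint_{Q_I}y\,\Delta F\,dx\,dy\Big).
\]
Its drift is
\begin{equation}\label{drift}
d_I(F)=\frac1{|I|}\iint_{T_I}y\,\Delta F\,dx\,dy .
\end{equation}
The next lemma is a local form of Korenblum's estimates for premeasures \cite{K1}.

\begin{lemma}\label{average}
There are signed measures $\lambda_I$ of total mass $1$, obtained from $\lambda_{I_0}$ by translation and dilation, such that
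\[
\Big|F_I-\int F\,d\lambda_I\Big|\lesssim\sup|\Dh F|
\]
for every regular $F$. The measure $|\lambda_I|$ is at most a constant times an average of normalized arc length measures on circles which touch $\R$ at an endpoint of $I$ and have radius in $[2|I|/3,|I|]$.
\end{lemma}

\begin{proof}
The argument is scale invariant, so let $I=I_0$. Put $s_j(z)=y/|z-j|^2$ for $j=0,1$. These functions are harmonic, $|\nabla s_j|=s_j/y$, and $\{s_j=s\}$ is the circle of radius $1/(2s)$ which touches $\R$ at $j$. Take a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Let
\[
\Psi=y\,\chi(s_0)\chi(s_1)\ \text{ in } Q_I,\qquad \Psi=0\ \text{ elsewhere}.
\]
On the top and the vertical sides of $Q_I$ we have $\max(s_0,s_1)\ge4/5$, so $\Psi$ is smooth in the half-plane. Its Laplacian is supported in the two bands $1/2\le s_j\le3/4$, where it is $O(1/y)$. By the coarea formula, $d\lambda_I=-\Delta\Psi\,dx\,dy$ is a finite measure which is dominated as stated.

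Now $\Psi$ is the Green potential of $\lambda_I$, and $\partial_y\Psi=\one_I$ on $\R\setminus\{0,1\}$. The representation of $F$ and Fubini's theorem give Green's formula
\[
\int F\,d\lambda_I=\int_I\varphi\,dx-\iint\Psi\,\Delta F\,dx\,dy.
\]
Taking $F=1$ shows that $\lambda_I$ has mass $1$. In $Q_I$ we have $0\le y-\Psi\le y$, and $y-\Psi$ vanishes outside two disks which touch $\R$. Hence $\iint_{Q_I}(y-\Psi)y^{-2}dx\,dy<\infty$, and the estimate follows.
\end{proof}

\begin{lemma}\label{flat}
Let $F\in\F$ be regular.
\begin{enumerate}[(i)]
\item $\int F\,d|\lambda_I|\lesssim F(z_I)$ and $|F_I|\lesssim F(z_I)$.
\item There are $\eta_0,L_0>0$, depending only on $\alpha$, such that $F_I\ge F(z_I)/2$ whenever
\[
F(z_I)\ge L_0\quad\text{and}\quad\iint_{T_I}|\nabla\log F|^2\,dx\,dy\le\eta_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemmas \ref{harnack} and \ref{average}. Suppose that (ii) fails. Take counterexamples with $L_0\to\infty$ and $\eta_0\to0$, rescale their intervals to $I_0$, and divide each function by its value at $z_{I_0}$. Call the resulting functions $g_j$. By Lemma \ref{harnack}(i), a subsequence converges locally uniformly in the half-plane. The limit is harmonic, and its gradient vanishes on $T_{I_0}$, so it equals $1$.

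On each circle in Lemma \ref{average}, the upper limit of the means of $g_j$ is at most $1$, by Lemma \ref{harnack}(iii). As $g_j\ge0$, it follows that $g_j\to1$ in $L^1$ of that circle. The means are uniformly bounded, and so $\int g_j\,d\lambda_{I_0}\to1$. By Lemma \ref{average}, $F_I/F(z_I)\to1$ along our counterexamples, which is a contradiction.
\end{proof}

\section{Bounded solutions of the curvature equation}\label{eqsec}

In this section $f$ is normalized, and we study the equation
\begin{equation}\label{pde}
\Dh v=e^{v-w}.
\end{equation}
A \textit{subsolution} is a continuous function $s:\D\to[-\infty,\infty)$ which is subharmonic and satisfies $\Dh s\ge e^{s-w}$ in the sense of distributions.

\subsection{The solutions $v_N$.}

\begin{prop}\label{solutions}
For each $N\ge2$ there is a regular solution $v=v_N\in\F$ of \eqref{pde} such that
\[
v=N-G[\Dh v],\qquad v\le w+\log C_0 .
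\]
It dominates every subsolution $s\le N$. In particular, $v_N$ increases with $N$.
\end{prop}

\begin{proof}
The function $N-e^NG[e^{-w}]$ is a subsolution and the constant $N$ is a supersolution. By monotone iteration, for each $r<1$ there is a solution between them in $|\z|<r$ with boundary value $N$. By the maximum principle, it dominates every subsolution $s\le N$ and decreases as $r$ increases. The limit $v$ as $r\to1$ is a solution in $\D$, and $0\le N-v\le e^NG[e^{-w}]$. Since $N-v$ is superharmonic and dominated by a potential, it equals $G[\Dh v]$. By \eqref{norm}, $v_N\ge v_2\ge1$.

It remains to bound $X=v-w$, which satisfies $\Dh X=e^X-1$. At a point of $|\z|<1/2$ where $X+2\log(1/4-|\z|^2)$ is maximal, we have $\Delta_\z X\le2(1/4-|\z|^2)^{-2}$. At that point, therefore, $e^X(1/4-|\z|^2)^2\le1/(2a)+1/16$. This gives $e^{X(0)}\le C_0$. By M\"obius invariance of the equation for $X$, the bound holds everywhere.
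\end{proof}

Let $(v_I)$ be the process of $v=v_N$, and let $k_I=d_I(v)$ be its drift. By \eqref{drift}, $k_I$ is comparable to the mean of $e^{v-w}$ over $T_I$. So, uniformly in $N$,
\begin{equation}\label{kest}
k_I\le C_1,\qquad b_Ie^{c\,v(z_I)}\lesssim k_I\lesssim b_Ie^{C_2v(z_I)},
\end{equation}
and we may take $C_2\ge1$. For fixed $N$ we also have
\begin{equation}\label{vI}
v_I=N-D_I,\qquad D_I=\frac1{|I|}\sum_{J\subset I}k_J|J|,\qquad \lim_{M\to\infty}\sum_{\ell(I)=M}D_I|I|=0 .
\end{equation}

\begin{prop}\label{full}
If $f$ is cyclic, then $\lim_{N\to\infty}k_I\ge c$ for every $I$.
\end{prop}

\begin{proof}
Let $\rho=1-|\z|^2$ and $\beta=\min(a,1/2)$. For $\delta>0$ put
\[
\phi=-\frac a\beta\log(\delta+\rho^\beta)-\log2 .
\]
Since $-\Delta_\z\rho^\beta=4\beta\rho^{\beta-2}(\rho+(1-\beta)|\z|^2)\ge2\beta\rho^{\beta-2}$, we have
\[
\Dh\phi\ge\frac12\cdot\frac{\rho^\beta}{\delta+\rho^\beta}\ge e^{\phi-w_0}.
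\]
For a nonzero polynomial $q$, consider
\[
s=p\log|q|+\phi-G\big[e^{\phi-w_0}(|qf|^p-1)^+\big].
\]
This function is bounded above, and $\Dh s\ge e^{\phi-w_0}|qf|^p\ge e^{s-w}$. Hence $s\le v_\infty:=\lim v_N$.

Let $qf\to1$ in $A^p_\alpha$. The $L^1(\D)$ norm of the potential above is at most a constant, depending on $\delta$, times $\int\big||qf|^p-1\big|\,dA_\alpha$, so it tends to $0$. We obtain $v_\infty\ge\phi-p\log|f|$ almost everywhere. Letting $\delta\to0$ gives $v_\infty\ge w-\log2$ almost everywhere, and the claim follows by monotone convergence.
\end{proof}

\subsection{A dyadic supersolution.} The dyadic counterpart of \eqref{pde} is $d_I(X)=b_Ie^{X_I}$. We need a supersolution of this equation of size at most $Cv(z_I)$. A multiple of $(v_I)$ will not do, since $v_I$ may be much smaller than $v(z_I)$. But by Lemma \ref{flat} this happens only where $\log v$ has a large gradient, and there $\log v$ is strongly superharmonic.

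\begin{prop}\label{super}
For each $N\ge2$ there is a process $Y$ such that, for all $I$,
\[
d_I(Y)\le b_Ie^{Y_I},\qquad N-CD_I\le Y_I\le Cv(z_I).
\]
\end{prop}

\begin{proof}
We have $\Delta\log v=\Delta v/v-|\nabla\log v|^2$. By Lemma \ref{harnack}(i), $|\Dh\log v|\lesssim1$. Since $|\nabla\log v|^2\le\Delta(v^2)$ and $v^2$ is bounded, $\log v$ is regular. Lemmas \ref{average} and \ref{flat}(i), together with Jensen's inequality, give
\begin{equation}\label{logv}
|(\log v)_I|\lesssim1+\log v(z_I).
\end{equation}
Put $B=4C_1/\eta_0$ and $Z_I=v_I+B(\log v)_I$. Then $|Z_I|\lesssim v(z_I)$. From $\Delta(v+B\log v)\le(1+B)\Delta v$ we obtain
\[
d_I(Z)\le(1+B)k_I,\qquad Z_I\ge N-(1+B)D_I .
\]
Choose $L_1\ge L_0$ so large that $v(z_I)\ge L_1$ implies both $v\ge B$ on $T_I$ and $B|(\log v)_I|\le v(z_I)/4$. This is possible by Lemma \ref{harnack}(i) and \eqref{logv}. We claim that for every $I$,
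\begin{equation}\label{alt}
d_I(Z)\le0\quad\text{or}\quad Z_I\ge v(z_I)/4-C .
\end{equation}
If $v(z_I)<L_1$, the second inequality is clear. Suppose that $v(z_I)\ge L_1$. If $\iint_{T_I}|\nabla\log v|^2\le\eta_0$, the second inequality follows from Lemma \ref{flat}(ii). Otherwise \eqref{drift} gives
\[
d_I(Z)\le2k_I-\frac B2\iint_{T_I}|\nabla\log v|^2\,dx\,dy\le2C_1-\frac{B\eta_0}2=0 .
\]
This proves \eqref{alt}.

Let $Y=4C_2Z+C_3$ with $C_3>0$. The bounds on $Y_I$ follow from those on $Z_I$, and the drift inequality is trivial when $d_I(Z)\le0$. In the other case of \eqref{alt}, the estimate \eqref{kest} gives $b_Ie^{Y_I}\ge c\,e^{C_3}k_I$. This exceeds $4C_2(1+B)k_I\ge d_I(Y)$ once $C_3$ is large.
\end{proof}

\section{Characterization of cyclic vectors}\label{proofsec}

We now prove Theorem \ref{main}. A function with a zero in $\D$ is not cyclic, so by Lemma \ref{normlemma} we may assume that $f$ is normalized. By Lemma \ref{flat}(i) and Proposition \ref{solutions},
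\begin{equation}\label{root}
|v_{I_0}|\lesssim w(z_{I_0})\lesssim1
\end{equation}
uniformly in $N$.

\subsection{Necessity.} Let $f$ be cyclic. Condition (ii) holds by Theorem \ref{kor}. Let $\theta$ be a partition with $\E_f(\theta)<\infty$. Fix $N$ and put $\Sigma=\sum_IS'_I|I|k_I$, which is finite by \eqref{vI}. The process $(v_I)$ is bounded, so we can let $M\to\infty$ in \eqref{stop}. Using Lemma \ref{flat}(i), \eqref{kest} and \eqref{root}, we get
\[
\Sigma=\sum_I\theta_I|I|v_I-v_{I_0}\le C+C\sum_I\theta_I|I|\log^+\frac{k_I}{b_I}.
\]
For $0<t<1$ and $\theta_I>0$, write $k_I/b_I$ as the product of $\theta_I/b_I$, $tk_IS_I/\theta_I$ and $1/(tS_I)$. Then
\[
\theta_I\log^+\frac{k_I}{b_I}\le\theta_I\log^+\frac{\theta_I}{b_I}+tk_IS_I+\theta_I\log\frac1t+\theta_I\log\frac1{S_I}.
\]
For each $x$ we have $\sum_{I\ni x}\theta_I\log(1/S_I)\le\int_0^1\log(1/s)\,ds=1$. Also $\sum k_IS_I|I|\le\Sigma+C_1$. Thus
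\[
\Sigma\le C\big(1+\E_f(\theta)+\log(1/t)+t\Sigma\big).
\]
Choosing $t$ small, we find $\Sigma\lesssim1+\E_f(\theta)$, uniformly in $N$. Let $N\to\infty$. Proposition \ref{full} and \eqref{time} show that $\Lambda(\theta)<\infty$, which proves (iii).

\subsection{A recursion.} For the rest of the section we assume (iii). We first make it quantitative.

\begin{lemma}\label{quant}
There is $\eps>0$ such that $\eps\Lambda(\theta)\le1+\E_f(\theta)$ for all partitions $\theta$.
\end{lemma}

\begin{proof}
Otherwise there are partitions $\theta^j$, $j\ge1$, of finite entropy with $\Lambda(\theta^j)\ge4^j(1+\E_f(\theta^j))$. Form the convex combination in which $\theta^j$ has weight $2^{-j}/(1+\E_f(\theta^j))$, and give the remaining weight to the partition supported on $I_0$. Since $\E_f$ is convex and $\Lambda$ is linear, this partition violates (iii).
\end{proof}

Fix $n\ge1$. Let $\eps_I=\eps$ if $\ell(I)<n$, and $\eps_I=0$ otherwise.

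\begin{lemma}\label{recursion}
For all sufficiently large $N$ there is a bounded process $U\le N$ such that
\[
d_I(U)\ge\eps_I,\qquad U_{I_0}\ge-4,\qquad U_I\lesssim v_N(z_I),\qquad\lim_{M\to\infty}\sum_{\ell(I)=M}(N-U_I)|I|=0 .
\]
\end{lemma}

\begin{proof}
Consider the recursion
\begin{equation}\label{rec}
e^{-U_I}=b_I+e^{\eps_I-\overline U_I}.
\end{equation}
Solve it upwards from the value $N$ on a level $M\ge n$. The solutions are at most $N$ and decrease as $M$ grows. Their drifts satisfy $d_I(U)=\eps_I+\log(1+b_Ie^{\overline U_I-\eps_I})\le\eps_I+e^Nb_I$. Hence they converge to a solution $U$ on the whole tree with
\[
0\le N-U_I\le\frac1{|I|}\sum_{J\subset I}(\eps_J+e^Nb_J)|J| .
\]
By \eqref{norm}, $U$ is bounded and has the last of the stated properties. Put $\pi_I=b_Ie^{U_I}\in(0,1)$. Then \eqref{rec} says that
\begin{equation}\label{Udrift}
d_I(U)=\eps_I-\log(1-\pi_I)\ge\eps_I+b_Ie^{U_I}.
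\end{equation}

Let $Y$ be the process of Proposition \ref{super}. If $U_I>Y_I$, then $d_I(U)\ge d_I(Y)$ by \eqref{Udrift}. So $(U-Y)^+$ has nonnegative drift. It is at most $CD_I$, and by \eqref{vI} it vanishes. Thus $U_I\le Y_I\lesssim v_N(z_I)$.

To estimate $U_{I_0}$, define $\theta=\theta^N$ from the top down by $\theta_I=\pi_IS_I$. Then $S'_I=(1-\pi_I)S_I$, and
\[
U_I+\log S_I=\log\frac{\theta_I}{b_I}=\overline U_I+\log S'_I-\eps_I .
\]
Taking these two expressions with the weights $\theta_I$ and $S'_I$ and summing over the levels below $M$, we obtain
\[
U_{I_0}=\sum_{\ell(I)<M}\theta_I|I|\log\frac{\theta_I}{b_I}-\eps\sum_{\ell(I)<n}S'_I|I|+\sum_{\ell(I)=M}S_I|I|(U_I+\log S_I).
\]
Let $R_N=1-\sum\theta_I|I|$, and define $\E_f(\theta)$ by the same formula as for partitions. We have $\theta\log(\theta/b)\ge\theta\log^+(\theta/b)-b$ and $s\log s\ge-1$. Letting $M\to\infty$ gives
\begin{equation}\label{value}
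U_{I_0}\ge\E_f(\theta^N)-\eps\sum_{\ell(I)<n}S'_I|I|+NR_N-2 .
\end{equation}

Suppose that $U_{I_0}<-4$ along a sequence $N\to\infty$. The sum in \eqref{value} is at most $n$, so along this sequence $\E_f(\theta^N)\le\eps n$ and $R_N\to0$. For every $t>1$ and every $M$,
\[
\sum_{\ell(I)>M}\theta^N_I|I|\le t\sum_{\ell(I)>M}b_I|I|+\frac{\eps n}{\log t}.
\]
These tails are therefore uniformly small, and a subsequence of $(\theta^N)$ converges termwise to a partition $\theta$. By \eqref{value}, \eqref{time} and Fatou's lemma, $\E_f(\theta)\le\eps n$ and $\E_f(\theta)\le\eps\Lambda(\theta)-2$. This contradicts Lemma \ref{quant}.
\end{proof}

\subsection{Construction of multipliers.} We now return from the tree to the disk. The damping by a telescoping sum used below is the device behind Jones's solution of the $\overline\partial$-equation \cite{J}.

\begin{prop}\label{multipliers}
There are $\eta\in(0,a)$, bounded outer functions $q_j$ and a zero-free $g\in A^p_{\alpha-\eta}$ such that $q_jf\to g$ in $A^p_\alpha$.
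\end{prop}

\begin{proof}
Fix $n$, take $N$ and $U$ from Lemma \ref{recursion}, and let $v=v_N$. The process $X_I=U_I+v_I$ has drift at least $\eps_I+k_I$. Define
\[
h=2N-\sum_Jd_J(X)\one_J .
\]
By Lemma \ref{recursion} and \eqref{vI}, $h$ is integrable and its mean over $I$ is $h_I=X_I-\sum_{J\supsetneq I}d_J(X)$. Put $K_I=\sum_{J\supsetneq I}k_J$. Lemmas \ref{recursion} and \ref{flat}(i), together with \eqref{root}, give
\begin{equation}\label{hI}
h_{I_0}\ge-C,\qquad h_I\le Cv(z_I)-\eps\min(\ell(I),n)-K_I .
\end{equation}

Let $z\in T_I$. We write $P_z$ as a positive combination of indicators of dyadic intervals $J\subset\R$ with $|J|\le|I|$. If $|J|=|I|$, let $\beta_J=\inf_JP_z$. If $|J|<|I|$, let $\beta_J=\inf_JP_z-\inf_{\hat J}P_z$, where $\hat J$ is the parent of $J$. Since $|(\log P_z)'|\le1/y$, we have
\[
P_z=\sum_J\beta_J\one_J,\qquad\sum_J\beta_J|J|=1,\qquad\beta_I|I|\ge c,\qquad0\le\beta_J\lesssim\frac{|J|}{|I|}\inf_JP_z .
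\]
By parts (i) and (ii) of Lemma \ref{harnack},
\[
\sum_J\beta_J|J|v(z_J)\lesssim\sum_{j\ge0}2^{-j}\int_\R P_z(t)\,v(t+i2^{-j}|I|)\,dt\lesssim\sum_{j\ge0}2^{-j}(v(z)+j)\lesssim v(z).
\]
Together with \eqref{hI}, this yields a constant $C_4$ such that
\[
P[h](z)=\sum_J\beta_J|J|h_J\le C_4v(z)-\eps\min(\ell(I),n)-cK_I,\qquad z\in T_I .
\]

Let $q_n$ be outer with $p\log|q_n|=P[h]/C_4$. It is bounded because $h\le2N$, and $|q_n(0)|\ge c$ by \eqref{hI}. The mean of $e^{v-w}$ over $T_I$ is comparable to $k_I$. So, for some $\eta\in(0,a)$ and $c_1>0$ independent of $n$,
\[
2^{\eta\min(\ell(I),n)}\int_{T_I}|q_nf|^p\,dA_\alpha\lesssim|I|\,k_Ie^{-c_1K_I}.
\]
Since $k_I\le C_1$, for every $x$ we have $\sum_{I\ni x}k_Ie^{-c_1K_I}\lesssim\int_0^\infty e^{-c_1s}\,ds$. Consequently,
\begin{equation}\label{gain}
\sum_I2^{\eta\min(\ell(I),n)}\int_{T_I}|q_nf|^p\,dA_\alpha\lesssim1 .
\end{equation}
A subsequence of $(q_nf)$ thus converges locally uniformly to some $g$, which is zero-free by Hurwitz's theorem. By \eqref{gain}, $g\in A^p_{\alpha-\eta}$, and the contribution of the levels beyond $M$ to $\int|q_nf|^p\,dA_\alpha$ is $O(2^{-\eta M})$ for $n\ge M$. Hence the convergence takes place in $A^p_\alpha$.
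\end{proof}

\subsection{Sufficiency.} Assume (ii) as well, and let $q_j$, $g$ and $\eta$ be as in Proposition \ref{multipliers}. Choose the logarithms so that $\log q_j+\log f\to\log g$, and fix $0<t<1$. By H\"older's inequality, the functions $|q_j^tf|^p=|q_jf|^{pt}|f|^{p(1-t)}$ are uniformly integrable with respect to $dA_\alpha$. Therefore
\[
g^tf^{1-t}=\lim_jq_j^tf\in[f].
\]
H\"older's inequality also shows that this function is in $A^p_{\alpha-t\eta}$. The same is then true of $g^tf^r$ for $0\le r\le1-t$, since $|g^tf^r|\le1+|g|+|g^tf^{1-t}|$.

Fix $q\ge1$ with $2/q\le t\eta/p$. There is $s_0>0$ such that $f^s\in A^{2q}$ for $0<s\le s_0$, and $\sigma_{f^s}=s\sigma_f=0$. By Theorem \ref{kor}, for each such $s$ there are polynomials $p_j$ with $p_jf^s\to1$ in $A^q$. It follows that
\[
\sup_{\z\in\D}\,(1-|\z|)^{t\eta/p}\,|p_j(\z)f^s(\z)-1|\to0 .
\]
If $s\le r\le1-t$ and $g^tf^r\in[f]$, then $p_jg^tf^r\to g^tf^{r-s}$ in $A^p_\alpha$, so $g^tf^{r-s}\in[f]$. Finitely many such steps give $g^t\in[f]$. Finally, $g^t\to1$ as $t\to0$ by dominated convergence. Thus $1\in[f]$, and Theorem \ref{main} is proved. \qed

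\section{An application of the cyclicity theorem}\label{appl}

This section contains the proof of Theorem \ref{below}. Note that $\psi(t)\lesssim1+t$ by concavity.

\subsection{The convergent case.} Let $f\in A^p_\alpha$ satisfy \eqref{lower}, and let $\int_1^\infty\psi(t)t^{-2}dt<\infty$. Theorem \ref{kor} applies to both $f$ and $1/f$, and $\sigma_{1/f}=-\sigma_f$. So $\sigma_f=0$, and it remains to check (iii). Let $\theta$ be a partition with $\E_f(\theta)<\infty$, and put
\[
\Lambda_n=\sum_{\ell(I)\le n}\theta_I|I|\ell(I),\qquad R_n=\sum_{\ell(I)>n}\theta_I|I| .
\]

Let $w$ and $b_I$ refer to the normalized function $\tilde f$ of Lemma \ref{normlemma}. Then $w\in\F$, so that $w(z_I)\lesssim1+\log^+(1/b_I)$ by Lemma \ref{harnack}(i). Moreover,
\[
\theta_I\log^+\frac1{b_I}\le\theta_I\log^+\frac{\theta_I}{b_I}+2\theta_I\log(2+\ell(I))+(2+\ell(I))^{-2}.
\]
Hence for each $\delta>0$ there is $C_\delta$ such that
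\begin{equation}\label{wsum}
\sum_{\ell(I)\le n}\theta_I|I|\,w(z_I)\le C_\delta+\delta\Lambda_n .
\end{equation}

Fix $n\ge1$. The function $W(z)=w(z+i2^{-n})$ is regular and belongs to $\F$. By Lemmas \ref{flat}(i) and \ref{harnack}(i), $W_I\lesssim w(z_I)$ for $\ell(I)\le n$. The function $u=w_0(\cdot+i2^{-n})$ depends only on $y$ and is decreasing. An integration by parts gives
\[
u_I=u(|I|)-|I|u'(|I|)\ge a\ell(I)\log2-C,\qquad\ell(I)\le n .
\]
Let $X_I$ be the mean of $p\log|f(x+i2^{-n})|$ over $I$. Since $u-W=p\log|\tilde f(\cdot+i2^{-n})|$ is harmonic and $|\tilde f|\le|f|$, we obtain
\[
X_I\ge u_I-W_I\ge a\ell(I)\log2-Cw(z_I),\qquad\ell(I)\le n .
\]
The process $X$ has no drift, $X_{I_0}=p\log|f(0)|$, and $X_I\ge-p\psi(n)$ for all $I$ by \eqref{lower}. Now \eqref{stop} with $M=n+1$ and \eqref{wsum} give
\[
\Lambda_n\lesssim1+\psi(n)R_n .
\]
Suppose that $\Lambda(\theta)=\infty$. Then $R_n>0$ for all $n$, and $\Lambda_j\lesssim\psi(j)R_j$ for large $j$. So for large $n$,
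\[
R_n\le\sum_{j>n}\frac{\Lambda_j}{j^2}\lesssim R_n\sum_{j>n}\frac{\psi(j)}{j^2}.
\]
This is impossible, since the last sum tends to $0$. By Theorem \ref{main}, $f$ is cyclic.

\subsection{The divergent case.} Let $\int_1^\infty\psi(t)t^{-2}dt=\infty$. Following the idea of \cite{BH}, we build a harmonic function which reaches the critical size on a large set. Here the construction only has to produce a partition violating (iii).

Let $c_0\in(0,p]$ be small and $n_0$ large. For $n\ge n_0$ put
\[
y_n=2^{-n-2^n},\qquad u_n=a\log(1/y_n),\qquad\tau_n=c_0\psi(2^{n-1}).
\]
Then $u_n\asymp2^n$ and $\tau_n\lesssim c_02^n$. For $n>n_0$ let $\gamma_n^*=(\tau_n-\tau_{n-1})/(u_n+\tau_n)$. These numbers are $O(c_0)$, and summation by parts shows that $\sum\gamma_n^*=\infty$. Set $\gamma_n=0$ if $\gamma_n^*<n^{-2}$. Otherwise let $\gamma_n$ be the power of $2$ with $\gamma_n\le\gamma_n^*<2\gamma_n$. We still have $\sum\gamma_n=\infty$. Define
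\[
s_{n_0}=0,\qquad s_n=\frac{s_{n-1}+\gamma_nu_n}{1-\gamma_n}.
\]
By induction, $s_n\le\tau_n$.

We construct sets $E_n$, families $\I_n$ of dyadic intervals and step functions $\varphi_n$, starting with $E_{n_0}=I_0$ and $\varphi_{n_0}=0$. If $\gamma_n=0$, then $\I_n$ is empty and nothing is changed. Otherwise divide $E_{n-1}$ into dyadic intervals of length $\delta_n=2^{-2^n}/\gamma_n$, and let $\I_n$ consist of their leftmost subintervals of length $2^{-2^n}$. Let $E_n$ be the rest of $E_{n-1}$. Put $\varphi_n=u_n$ on the intervals of $\I_n$, $\varphi_n=-s_n$ on $E_n$, and $\varphi_n=\varphi_{n-1}$ elsewhere. Note that $|E_n|=\prod_{n_0<m\le n}(1-\gamma_m)\to0$.

The difference $\varphi_n-\varphi_{n-1}$ is $O(2^n)$. If it is not zero, it has mean zero on every dyadic interval of length $\delta_n\le2n^22^{-2^n}$. Its Poisson integral is therefore $O(n^22^{n-2^n}/y)$. So $H=\lim P[\varphi_n]$ is harmonic in $\D$, and with $h_n=2^{-3\cdot2^{n-2}}$ we have
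\begin{equation}\label{strip}
H=P[\varphi_n]+O(1)\quad\text{in the strip } h_{n+1}\le y<h_n .
\end{equation}
Let $f$ be analytic with $p\log|f|=H$, so that $w=w_0-H$. In the $n$th strip we have $H\ge-\tau_n-C$ and $\log(1/(1-|\z|))\ge2^{n-1}$. Hence a constant multiple of $f$ satisfies \eqref{lower}.

\smallskip
\textit{The function $f$ belongs to $A^p_\alpha$.} We must bound $\iint e^{-w}y^{-1}dx\,dy$ over $Q_{I_0}$. Let $z$ be in the $n$th strip, and let $\omega$ be the harmonic measure at $z$ of the periodic extension of $\bigcup\I_n$. Off this set $\varphi_n\le u_{n-1}=(1/2+o(1))u_n$, while $w_0(z)\ge(3/4-o(1))u_n$. If $\omega\le1/4$, it follows that $P[\varphi_n](z)\le(5/8+o(1))u_n\le9w_0(z)/10$. Then $e^{-w}\lesssim y^{a/10}$, and these points make a finite contribution.

Suppose that $\omega>1/4$. The left endpoints of the intervals of $\I_n$ lie in $\delta_n\mathbb Z$, so all intervals but the nearest one, $I$, contribute $O(\gamma_n)$ to $\omega$. As $c_0$ is small, $I$ has harmonic measure at least $1/8$, and $z$ lies within $C|I|$ of $I$. We have $\varphi_n\le u_n$ everywhere, and $\varphi_n\le0$ on the adjacent interval of the same length to the right of $I$. Thus
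\[
P[\varphi_n](z)\le u_n(1-cy/|I|)\le u_n-c'y/y_n,\qquad e^{-w}\lesssim(y/y_n)^ae^{-c'y/y_n}.
\]
The points attached to $I$ therefore contribute $O(|I|)$. The intervals of $\bigcup_n\I_n$ are disjoint, and so $f\in A^p_\alpha$.

\smallskip
\textit{Condition (iii) fails.} Split each $I\in\I_n$ into the maximal dyadic intervals $J$ with $\operatorname{dist}(J,\R\setminus I)\ge|J|$. For each $j$, a bounded number of them have length $2^{-j}|I|$. Cut each such $J$ into $2^n$ equal intervals $K$. Let $\theta$ be $1$ on all the intervals $K$ so obtained, and $0$ on all others. Since $|E_n|\to0$, this is a partition.

Let $z\in T_K$. Then $y\asymp2^{-j}y_n$, and $z$ lies in a strip of index $m\ge n$ with $2^m\lesssim2^n+j$. We have $\varphi_m=u_n$ on $I$ and $|\varphi_m|\lesssim2^m$ everywhere. The harmonic measure of $\R\setminus I$ at $z$ is $O(2^{-n})$. By \eqref{strip}, $H(z)\ge u_n-C(1+j)$, and hence $w(z)\le C(1+j)$. Consequently,
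\[
\E_f(\theta)\lesssim\sum_n\sum_{I\in\I_n}|I|\sum_j2^{-j}(1+j)<\infty .
\]
On the other hand, $\Lambda(\theta)\gtrsim M_n:=\sum_{n_0<m\le n}u_m\gamma_m|E_{m-1}|$ for every $n$. As $\varphi_n$ has mean zero, $M_n=s_n|E_n|$. Since $s_{n-1}\le u_n$, we get $M_n\ge(1+\gamma_n)M_{n-1}$. These numbers are eventually positive, so they tend to infinity, and $\Lambda(\theta)=\infty$.

By Theorem \ref{main}, $f$ is not cyclic. This completes the proof of Theorem \ref{below}. \qed

\end{document}
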